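\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}\newcommand{\M}{\mathfrak M}\newcommand{\B}{\mathfrak B}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Cone}{Cone}
\newcommand{\Com}{\mathsf{Com}}

\begin{document}

\title[Categorification of the Drinfeld--Beck isomorphism]{Categorification of the Drinfeld--Beck isomorphism: affine KLR algebras and preprojective stacks}
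\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a simply-laced simple Lie algebra of rank at least four, we construct derived equivalences between quotients of affine KLR algebras and categories of coherent sheaves on moduli stacks of preprojective modules. They intertwine multiplication by the Drinfeld generators, and so lift Beck's identification of the Kac--Moody and loop presentations on the subalgebra $U_q(\mathfrak n[t])$.
\end{abstract}

\maketitle

\section{Introduction}

A quantum affine algebra has two presentations, and each has led to its own kind of categorification. The Kac--Moody presentation is categorified by KLR algebras and the 2-category $\mathcal U_Q(\hat\g)$ \cite{KL,Ro}, which come from constructible sheaves \cite{VV1}. The loop presentation comes from coherent sheaves. It appears in the $K$-theory of quiver varieties \cite{Na2} and in the $K$-theoretic Hall algebra of a preprojective algebra \cite{SV,VV2}, and the Hall product is defined on the derived category itself \cite{PS}.

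Beck \cite{Be} identified the two presentations by means of Lusztig's internal braid group action: translations in the affine braid group carry Chevalley generators to Drinfeld generators. Abram, Lamberto-Egan, Lauda and Rose \cite{ALLR} lifted Lusztig's operators to 2-functors, and proposed a categorical form of Beck's construction as an application. Shan, Varagnolo and Vasserot \cite{SVV} posed the problem of comparing the KLR and coherent categorifications, and solved it for $\mathfrak{sl}_2$. In this article we make the comparison in higher rank. Throughout, $\g$ is of type $A_r$ or $D_r$ with $r\ge4$, or $E_6,E_7,E_8$, and the ground field is $\C$.

\subsection{Categorifying the Drinfeld--Beck isomorphism}

Let $I$ be the set of nodes of $\g$ and $Q_+$ the positive cone of its root lattice. For $\beta\in Q_+$, let $\cM_\beta$ be the derived stack of $\beta$-dimensional modules over the preprojective algebra. The group $\C^\times$ scales the arrows, and $\{1\}$ denotes the equivariant shift. The categories
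\[
\cH_\beta=D^b\mathrm{Coh}^{\C^\times}(\cM_\beta)
\]
carry a Hall product $*$, and the Drinfeld generators are objects $\cO_{i,n}\in\cH_{\alpha_i}$ with $n\in\Z$. Let $\cH^+_{\beta,n}\subset\cH_\beta$ be the graded thick subcategory generated by the products $\cO_{i_1,n_1}*\dots*\cO_{i_r,n_r}$ with $n_k\geq0$ and $\sum n_k=n$.

On the other side, let $R(\beta+n\delta)$ be the KLR algebra of $\hat\g$. Call a word \emph{bad} if it has a nonempty final segment whose weight modulo $\delta$ is not in $Q_+\setminus\{0\}$. Let $R^+(\beta+n\delta)$ be the quotient by the idempotents of the bad words. Here the Drinfeld generators are the root modules $\Delta_{i,n}$ of weight $\alpha_i+n\delta$, and the product $\circ$ is induction.

\begin{thm}\label{thm:main}
For all $\beta\in Q_+$ and $n\ge0$ there are equivalences of triangulated categories
\[
\Psi\colon D^b\big(R^+(\beta+n\delta)\text{-gmod}\big)\xrightarrow{\ \sim\ }\cH^+_{\beta,n}.
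\]
They take the grading shift $\la1\ra$ to $[1]\{-1\}$ and the unit to the unit, and there are natural isomorphisms
\[
\Psi(\Delta_{i,m}\circ M)\cong\cO_{i,m}*\Psi(M)\qquad(i\in I,\ m\ge0).
\]
Every object of $\cH_\beta$ lies in $\bigoplus_n\cH^+_{\beta,n}$ after tensoring with a large power of the determinant of the tautological bundle.
\end{thm}

Thus all of $\cH_\beta$ is described by affine KLR algebras. The stacks of types $A_1,A_2,A_3$ occur among those of type $A_4$, so every simply-laced Dynkin preprojective stack is covered. The known structure of KLR algebras now passes to coherent sheaves.

\begin{cor}\label{cor:main}
The category $\cH^+_{\beta,n}$ has a tilting object with graded endomorphism algebra $R^+(\beta+n\delta)$. It has a bounded $t$-structure whose heart is an affine highest weight category containing all the generating products. The functor $\Psi$ induces an algebra isomorphism
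\[
U_q(\mathfrak n[t])\cong\bigoplus_{\beta,n}K_0(\cH^+_{\beta,n})\otimes\Q(q),
\]
under which the simple objects of the heart give, up to shift, the dual canonical basis.
\end{cor}

The theorem has two limitations. The equivalence commutes with multiplication by each generator, but we do not construct a monoidal structure on it; the equivalence of \cite{SVV} is likewise only shown there to be weakly monoidal. Also, $\Psi$ is obtained as a limit along an ultrafilter, and we do not prove that it is canonical.

\subsection{The role of the braid group action}

We let both categories act on coherent sheaves on quiver varieties, and then let the framing tend to infinity. Cautis, Kamnitzer and Licata \cite{CKL2} constructed functors $E_i,F_i$ for $i\in I$ on these varieties, together with an affine braid group action. Conjugation defines $E_0$ and $F_0$, and we prove that the affine KLR algebra then acts (Theorem~\ref{thm:action}). The internal braid group action shows that $\Delta_{i,n}$ and $\cO_{i,n}$ act by the same functor. In the limit, both categories embed fully faithfully with the same image.

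Extracting KLR relations from deformation classes is an idea of \cite{CKL1} and of Cautis \cite{Ca2}. He obtains the relations modulo so-called transient maps, under hypotheses on the weights. We need the exact relations, and prove them directly. The passage between the two presentations was used for categorical actions in type $A$ by Cautis and Koppensteiner \cite{CKo}; see \cite{CLi} for level one. The relation between root modules and Rickard complexes is studied by McNamara \cite{Mc2}.

\section{The quantum affine algebra and its two categorifications}

\subsection{Root datum and Lusztig symmetries}

Let $\hat I=I\sqcup\{0\}$ and $\alpha_0=\delta-\vartheta$, where $\vartheta$ is the highest root. For distinct nodes, write $i\sim j$ if they are adjacent and $i\perp j$ otherwise. Any four nodes of $\hat I$ span a forest of finite type. Put $\mu_i=(\mu,\alpha_i)$ and $\mu^2=(\mu,\mu)$. Let $\omega_i$ be the fundamental weights of $\g$, and $\varrho$ their sum. The extended affine Weyl group is $\widetilde W=W\ltimes P=\hat W\rtimes\Omega$, and $t_\xi\alpha=\alpha-(\xi,\alpha)\delta$.

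Repeat a reduced word for $t_{-2\varrho}$ to get a sequence $k_1,k_2,\dots$. Set $x_r=s_{k_1}\cdots s_{k_r}$ and $\beta_r=x_{r-1}\alpha_{k_r}$. The $\beta_r$ are the roots $\gamma+n\delta$ with $\gamma$ a positive root of $\g$ and $n\ge0$.

Let $U^-$ be the negative half of $U_q(\hat\g)$. We write $\mathsf T_i$ for Lusztig's $T''_{i,1}$, so that $\mathsf T_iF_j=F_jF_i-qF_iF_j$ for $i\sim j$. On integrable modules it is conjugation by $\sum_b(-q)^bE_i^{(b-\mu_i)}F_i^{(b)}1_\mu$. The root vectors $\mathsf T_{x_{r-1}}F_{k_r}$ generate $U_q(\mathfrak n[t])\subset U^-$.

In a graded category we put $\Hom^d(X,Y)=\Hom(X,Y\la d\ra)$, and $q$ acts as $\la-1\ra$. Thick subcategories are always taken to be closed under grading shifts.

\subsection{KLR algebras}

We use the KLR relations of \cite[\S3]{ALLR} with $t_{ij}=1$ for $i\perp j$ and $t_{ij}=-t_{ji}=\pm1$ for $i\sim j$. The algebra does not depend on these signs up to isomorphism. Let $P_j=R(\alpha_j)$ and $\cA_{\beta,n}=D^b(R^+(\beta+n\delta)\text{-gmod})$, where modules are finitely generated. Fix a convex order that begins $\beta_1\succ\beta_2\succ\cdots$. We use the following results of \cite{Mc1,KM,Kl}.

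\begin{enumerate}
\item[(R1)] Graded modules over $R(\beta+n\delta)$ form an affine highest weight category of finite global dimension. The $R^+$-modules are those whose composition factors are labelled by partitions into the roots $\beta_r$. These labels form a lower set, so $\cA_{\beta,n}\to D^b(R\text{-gmod})$ is fully faithful. The standard $R^+$-modules are summands of products of root modules $\Delta(\beta_r)$. Full faithfulness also holds for the modules with no word beginning with $i$, and for those with no word ending with $i$.
\item[(R2)] We have $\Delta(\beta_r)=L(\beta_r)[z]$, where $L(\beta_r)$ is the cuspidal simple module and every dot $x$ acts as $x+z$.
\item[(R3)] If $\beta'\succ\beta''$ is a minimal pair of real roots with sum $\beta_r$, then $\Delta(\beta_r)$ is the cokernel of an injection $\Delta(\beta')\circ\Delta(\beta'')\la-1\ra\to\Delta(\beta'')\circ\Delta(\beta')$.
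\end{enumerate}

We also need the reflection functors of \cite{Kat,Mu}; see also \cite{KKOP,Mc2}.

\begin{enumerate}
\item[(R4)] There is a monoidal equivalence $\cS_i$, lifting $\mathsf T_i$, from modules with no word ending with $i$ to modules with no word beginning with $i$. These functors satisfy the braid relations, and $\Delta(\beta_r)=\cS_{x_{r-1}}P_{k_r}$. The composite $\cS_x$ is defined on every module whose letters $j$ all satisfy $x\alpha_j>0$. If $k\perp j$, then $\cS_kP_j=P_j$. If $k\sim j$, then $\cS_j\cS_kP_j=P_k$, and $\cS_kP_j$ is the cokernel of the injective crossing $P_k\circ P_j\la-1\ra\to P_j\circ P_k$.
\end{enumerate}

Put $\Delta_{i,n}=\Delta(\alpha_i+n\delta)$ and $\bar\Delta_{i,n}=L(\alpha_i+n\delta)$. For a sequence $\mathbf a$ of pairs $(i,n)$, let $\Delta_{\mathbf a}$ and $\bar\Delta_{\mathbf a}$ be the corresponding products.

\begin{lemma}\label{lem:klr}
The $\Delta_{\mathbf a}$ of weight $\beta+n\delta$ generate $\cA_{\beta,n}$. Up to shift, every nonzero graded $R^+$-module receives a nonzero map from some $\Delta_{\mathbf a}$, and every simple one embeds in some $\bar\Delta_{\mathbf a}$.
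\end{lemma}

\begin{proof}
Let $\beta_r=\gamma+n\delta$ with $\gamma$ not simple. Then $\beta_r=\beta_s+\beta_{s'}$ for some $s<r<s'$, and an innermost such pair is minimal. Use (R3) and induction on the height of $\gamma$. This shows that each standard module lies in the thick subcategory generated by the $\Delta_{\mathbf a}$, and is a quotient of a shift of one of them. The standard modules generate. A nonzero module receives a nonzero map from the standard module of a maximal composition factor. This proves the first two claims.

If $L$ is simple, a nonzero map $\Delta_{\mathbf a}\to L$ of maximal degree is killed by all the variables $z$, so it factors through $\bar\Delta_{\mathbf a}$. Graded duality fixes simple modules and reverses products, up to shift. This gives the last claim.
\end{proof}

\subsection{The Hall category}

Let $V$ be an $I$-graded space of dimension $\beta$. Let $\mathbf R$ be the space of representations of the doubled quiver on $V$, let $G=\prod GL(V_i)$, and let $\mathsf m\colon\mathbf R\to\mathfrak{gl}=\mathrm{Lie}\,G$ be the moment map. Then $\cM_\beta$ is the quotient by $G$ of the derived zero locus of $\mathsf m$.

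Fix a subspace $V'\subset V$ with $\dim V'=\gamma$ and $\dim V/V'=\beta$. The same construction, with the representations and the parabolic subalgebra preserving $V'$, gives a correspondence
\[
\cM_\beta\times\cM_\gamma\xleftarrow{\ \mathsf q\ }\cM_{\beta,\gamma}\xrightarrow{\ \mathsf p\ }\cM_{\beta+\gamma}.
\]
We use the Hall product of \cite{PS,VV2}, twisted by a line bundle:
\[
M*M'=\mathsf p_*\mathsf q^*\Big(\big(M\otimes\textstyle\bigotimes_i(\det V_i)^{-(\alpha_i,\gamma)}\big)\boxtimes M'\Big).
\]

We have $\cM_{\alpha_i}=[\mathrm{Spec}\,\C[\epsilon]/\C^\times]$, with $\epsilon$ of cohomological degree $-1$ and weight $2$. Define
\[
\cO_{i,n}=\C\otimes V_i^{n},\qquad\bar\cO_{i,n}=\C[\epsilon]\otimes V_i^n\la-2\ra[1],\qquad\text{where }\la1\ra=[1]\{-1\}.
\]
Thus $\bar\cO_{i,n}$ is the cone of the nonzero map $\cO_{i,n}\la-2\ra\to\cO_{i,n}$. Write $\cO_{\mathbf a}$ and $\bar\cO_{\mathbf a}$ for products. The scalars in $G$ act on $\cH^+_{\beta,n}$ with weight $n$ plus a constant depending only on $\beta$.

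For a complete graded flag $y$ in $V$, let $\mathbf R_y\subset\mathbf R$ and $\mathfrak b_y\subset\mathfrak{gl}$ be the subspaces preserving $y$. Let $\mathfrak n_y$ be the nilradical of $\mathfrak b_y$. Unwinding the product, $\cO_{\mathbf a}$ is the direct image of a character of the Borel subgroup $B_y$ from the stack
\[
[\,(\text{derived zero locus of }\mathsf m\colon\mathbf R_y\to\mathfrak n_y)/B_y\,].
\]
If $\mathbf a$ has length $r$, then $\bar\cO_{\mathbf a}\la2r\ra[-r]$ is obtained in the same way with $\mathfrak b_y$ in place of $\mathfrak n_y$.

\begin{lemma}\label{lem:gen}
The $\cO_{\mathbf a}$, with arbitrary $n_k\in\Z$, generate $\cH_\beta$.
\end{lemma}

\begin{proof}
Characters generate the perfect complexes on the stacks just displayed, and these stacks are proper over $\cM_\beta$. By \cite[Theorem 7.8.2 and \S8.4]{AG}, the direct images of perfect complexes generate, provided that each point of the stack of singularities of $\cM_\beta$ pulls back to zero at some point above it. Such a point is a module with an endomorphism $\phi$, and its pullback at $y$ is the class of $\phi$ in $\mathfrak{gl}/\mathfrak b_y$. So we need a $\phi$-stable complete flag of submodules. In Dynkin type all simple modules are one-dimensional. Take a homogeneous eigenvector of $\phi$ in the socle, and induct.
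\end{proof}

Tensoring with $\det V$ raises every $n_k$ by one. So Lemma~\ref{lem:gen} gives the last assertion of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:neg}
We have $\Hom(\cO_{\mathbf b},\bar\cO_{\mathbf a}\la d\ra[k])=0$ for all $k<0$ and all $d$.
\end{lemma}

\begin{proof}
Call $k$ the \emph{total degree}. It is the cohomological degree plus the weight. Identify $\mathfrak{gl}$ with its dual, and consider the Koszul algebras
\[
A=\C[\mathbf R]\otimes\Lambda\mathfrak{gl},\qquad A_y=\C[\mathbf R_y]\otimes\Lambda(\mathfrak{gl}/\mathfrak b_y),\qquad\bar A_{y'}=\C[\mathbf R_{y'}]\otimes\Lambda(\mathfrak{gl}/\mathfrak n_{y'}).
\]
Here $y$ and $y'$ run over the flag varieties $\mathcal Y,\mathcal Y'$ of types $\mathbf b,\mathbf a$. Both have the same dimension $f$. By Serre duality on $\mathcal Y$, our $\RHom$ is $R\Gamma(\mathcal Y\times\mathcal Y',\mathcal C)^G[f+r]$ up to a grading shift. The fibre of $\mathcal C$ is $\RHom_A(A_y,\bar A_{y'})$ tensored with a line.

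Resolve $A_y$ over $A$ by adjoining Tate variables that kill $\mathbf R_y^\perp$ and $\mathfrak b_y$. They have total degree zero. The fibre of $\mathcal C$ becomes
\[
\C[\mathbf R_{y'}]\otimes\Lambda(\mathfrak{gl}/\mathfrak n_{y'})\otimes\Lambda(\mathbf R/\mathbf R_y)\otimes\C[\mathfrak b_y],
\]
and the generators of the four factors have total degrees $1,1,0,0$. The differential is the Koszul differential of $\mathfrak b_y\to\mathfrak{gl}/\mathfrak n_{y'}$, plus terms that raise the degree in $\C[\mathbf R_{y'}]$. That linear map has rank $r+\ell$, where $\ell=\dim\mathfrak n_y/(\mathfrak n_y\cap\mathfrak n_{y'})$. Hence the fibre has no cohomology in total degree below $r+\ell$.

The $G$-orbit of $(y,y')$ has codimension $f-\ell$. So the local cohomology of $\mathcal C$ along every orbit vanishes below total degree $f+r$, and the same holds for $R\Gamma(\mathcal C)$.
\end{proof}

\section{Defining the affine action on quiver varieties}

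\subsection{The kernels of Cautis, Kamnitzer and Licata}

In this subsection and the next we allow any finite graph without loops or multiple edges, because we will sometimes attach an extra node. Fix $\lambda=\sum w_i\omega_i$ and a graded space $W$ of dimension $w$. For $\mu=\lambda-\beta$, the quiver variety $\M_\mu$ parametrizes triples
\[
B\in\mathbf R,\qquad a\colon W\to V,\qquad b\colon V\to W,\qquad\mathsf m(B)+ab=0,
\]
such that $\ker b$ contains no nonzero $B$-stable graded subspace \cite{Na1}. It is empty, or smooth and connected of dimension $\lambda^2-\mu^2$. The group $\C^\times$ scales all the maps with weight one.

We work with equivariant Fourier--Mukai kernels. Their Hom spaces are finite-dimensional, so the Krull--Schmidt theorem holds. The diagonal $\one_\mu$ of a nonempty variety has $\End^{<0}=0$ and $\End^0=\C$. The following is proved in \cite{CKL1,CKL2} and \cite[\S2]{CK}.

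\begin{enumerate}
\item[(Q1)] There are kernels $E_i^{(r)},F_i^{(r)}$, given by products of determinants of tautological bundles on Nakajima's Hecke correspondences. They satisfy the commutation, Serre and divided power relations up to isomorphism. The right and left adjoints of $E_i^{(r)}\one_\mu$ are $F_i^{(r)}\la\pm r(\mu_i+r)\ra$. On the correspondence $\B$ of pairs $V'\subset V$ with $\dim V'=\gamma=\sum\gamma^j\alpha_j$ and quotient line $\mathcal L$ at $i$, we have
\begin{equation}\label{eq:F}
F_i=\cO_\B\otimes\mathcal L^{\,w_i-1-(\alpha_i,\gamma)}\{\gamma^i\}.
\end{equation}
\item[(Q2)] Deforming the moment map equation attaches a class in $\End^2(\one_\mu)$ to each linear form $\theta$ on the root lattice. We also call this class $\theta$. The endomorphism $[\theta,X]=\theta X-X\theta$ is the obstruction to deforming a kernel $X$. We have $[\theta,E_i]=\theta(\alpha_i)x_i$ for an endomorphism $x_i$, the \emph{dot}. On $E_i^2=E_i^{(2)}\la1\ra\oplus E_i^{(2)}\la-1\ra$, the degree zero matrix entry of either dot is nonzero. For $i\sim j$ there is a map $E_iE_j\la-1\ra\to E_jE_i$ whose cone $E_{ij}$ satisfies $[\theta,E_{ij}]=0$ whenever $\theta(\alpha_i+\alpha_j)=0$.
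\end{enumerate}

The Rickard complex \cite{CR} has $E_i^{(b-\mu_i)}F_i^{(b)}\one_\mu\la-b\ra$ in degree $-b$ when $\mu_i\le0$. When $\mu_i\geq0$, the two factors are taken in the other order. Let $\Theta_i$ be its convolution. It lifts $\mathsf T_i$, and it differs from the kernel of \cite{CK} only by an equivariant shift.

\begin{enumerate}
\item[(Q3)] The $\Theta_i$ are invertible. The following hold after forgetting the $\C^\times$-action \cite{CK,CKL2}. The $\Theta_i$ satisfy the braid relations, and $\Theta_iE_j\cong E_j\Theta_i$ for $i\perp j$. For $i\sim j$ we have $\Theta_i\Theta_jE_i\cong E_j\Theta_i\Theta_j$, and $\Theta_iE_j\Theta_i^{-1}$ is a shift of $E_{ij}$ or $E_{ji}$. Finally,
\begin{equation}\label{eq:bern}
\det V_i\cong\Theta_i\Big((\det V_i)^{-1}\otimes\bigotimes_{j\sim i}\det V_j\Big)\Theta_i .
\end{equation}
\end{enumerate}
It is clear from the definitions that $\det V_j$ commutes equivariantly with $E_i,F_i,\Theta_i$ for $j\ne i$.

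\subsection{Compatibility with Rickard complexes}

Let $n=\mu_i\ge0$ and $N_i=W_i\oplus\bigoplus_{j\sim i}V_j$. Let $U\subset\M_\mu$ be the locus where $N_i\to V_i$ is onto. Its complement is the image of the Hecke correspondence with $\M_{\mu+\alpha_i}$, so it has codimension at least $n+1$. Over $U$ we have $\Theta_i=F_i^{(n)}\{n\}$. This is a line bundle on the graph of the open embedding $U\to\M_{s_i\mu}$ defined by
\begin{equation}\label{eq:refl}
0\to V_i'\{-1\}\to N_i\to V_i\{1\}\to0 .
\end{equation}
Over the image of $U$ we have $\Theta_i=E_i^{(n)}$, which is inverse to $F_i^{(n)}$.

\begin{lemma}\label{lem:equiv}
For the Dynkin graph of $\g$, the isomorphisms in (Q3) hold equivariantly.
\end{lemma}

\begin{proof}
Up to composition with equivalences, each kernel involved is $\one_\mu$ or $E_j$. Its non-equivariant endomorphism ring is thus nonnegatively graded, with $\C$ in weight zero. So each isomorphism holds equivariantly up to a shift $\{l\}$. Apart from \eqref{eq:bern}, the shift is fixed by Lusztig's identities in $K$-theory.

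For \eqref{eq:bern}, the sequence \eqref{eq:refl} gives $\det N_i=\det V_i\otimes\det V_i'\{-n\}$, while the two factors $\Theta_i$ contribute $\{n\}$. Thus $\cO_U\cong\cO_U\{l\}$, whether we start at $\mu$ or at $s_i\mu$. The affinization of $\M_\mu$ is birational, by semismallness \cite{Na1}. It sends the complement of $U$ into codimension at least two: for $n=0$, that complement is covered by projective lines. Hence all units on $U$ are constant, and $l=0$.
\end{proof}

The following device will be used twice. Attach a new node $j$ to $i$ and put $w_j=1$. The varieties with $V_j=0$ are the original ones. On them $\one_\mu$ is a shifted summand of $E_jF_j$, so precomposition with $E_j$ is faithful.

\begin{lemma}\label{lem:theta}
We have $s_i(\theta)\,\Theta_i=\Theta_i\,\theta$ in $\End^2(\Theta_i\one_\mu)$.
\end{lemma}

\begin{proof}
Suppose that $\mu_i\ge2$. The complement of $U$ has codimension at least three. So restriction to $U$ is injective on $\End^2(\Theta_i\one_\mu)\subset HH^2(\M_\mu)$, by the Hochschild--Kostant--Rosenberg theorem. The embedding \eqref{eq:refl} extends to the deformations and covers $s_i$ on the base, since it is the reflection functor of \cite{Na4}. Tautological bundles extend as well. This proves the identity when $\mu_i\geq2$.

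Now use descending induction on $\mu_i$, for all graphs at once. Attach $j$ as above, and extend $\theta$ by $\theta(\alpha_j)=0$. The identity holds at $\mu-\alpha_j$, and $s_i(\theta)$ vanishes on $\alpha_i+\alpha_j$. By (Q2) and (Q3),
\[
s_i(\theta)\,\Theta_iE_j=\Theta_iE_j\,\theta=\Theta_i\,\theta\,E_j .
\]
We may cancel $E_j$.
\end{proof}

\subsection{The affine generators}

Return to the graph of $\g$. Put $T_i=\Theta_i^{-1}$ and $Y^{\omega_i}=(\det V_i)^{-1}$. Then \eqref{eq:bern} is the Bernstein relation $Y^{\omega_i}\cong T_iY^{s_i\omega_i}T_i$. So the extended affine braid group acts by isomorphism classes of kernels. We have $T_{t_\xi}=Y^\xi$ for dominant $\xi$, and $T_0=Y^\vartheta T_{s_\vartheta}^{-1}$. Set $\Theta_x=T_{x^{-1}}^{-1}$, and write $T(X)$ for $TXT^{-1}$. Weights are now affine weights, and $\M_{\mu+\delta}=\M_\mu$.

\begin{prop}\label{prop:E0}
There is a kernel $E_0$ such that $T_x(E_i)\cong E_j$ whenever $x\in\widetilde W$ and $x\alpha_i=\alpha_j$, for $i,j\in\hat I$.
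\end{prop}

\begin{proof}
For $x\in\hat W$, the usual reduction to rank two \cite[40.1.2]{Lu} derives the statement from the relations
\[
T_j(E_i)\cong E_i\quad(i\perp j),\qquad T_iT_j(E_i)\cong E_j\quad(i\sim j).
\]
These are known within $I$, so the statement holds for $x\in W$ and $i,j\in I$. For $1\neq\pi\in\Omega$, let $k=\pi(0)$. Then $t_{\omega_k}\in\pi W$, and $Y^{\omega_k}$ commutes with $E_i$ for $i\in I\setminus\{k\}$. Hence
\begin{equation}\label{eq:pi}
\pi(E_i)\cong E_{\pi(i)}\quad\text{if }i,\pi(i)\in I .
\end{equation}

In type $A_r$, let $\pi$ be the rotation $i\mapsto i+1$ and put $E_0=\pi(E_r)$. Since $\pi^{r+1}=1$, it permutes all the $E_i$. Every rank two relation is then a rotation of one in $I$.

In types $D$ and $E$, let $a$ be the neighbour of $0$, so that $\vartheta=\omega_a$. Put $E_0=T_aT_0(E_a)$. For $j\in I\setminus\{a\}$, both $Y^\vartheta$ and $T_{s_\vartheta}$ commute with $E_j$, hence so does $T_0$. If $j\perp a$, then $T_j$ clearly commutes with $E_0$. If $b\in I$ and $b\sim a$, then $E_0=T_aT_0T_bT_a(E_b)$. The braid identity
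\[
T_b\,T_aT_0T_bT_a=T_aT_0T_bT_a\,T_0
\]
now gives $T_b(E_0)\cong E_0$. Consequently $T_bT_aT_0$ conjugates $(E_a,E_b,T_a,T_b)$ to $(E_0,E_a,T_0,T_a)$. This gives the last rank two relation, $T_0T_a(E_0)\cong E_a$. Finally, conjugation by the elements $T_iT_j$ extends \eqref{eq:pi} to all nodes.
\end{proof}

The proposition also holds for adjoints and divided powers, and with $\Theta_x$ in place of $T_x$. It defines $F_0$, and shows that $\Theta_0$ is a convolution of the Rickard complex at $0$. Since $Y^\xi$ commutes with $\theta$, Lemma~\ref{lem:theta} gives $[\theta,E_0]=\theta(\alpha_0)x_0$, where $\theta(\delta)=0$. It also shows that the isomorphisms of the proposition preserve dots.

Any two simple affine roots are carried into the finite simple roots by a single element of $\widetilde W$. Indeed, their finite parts span a lattice $A_2$ or $A_1^2$. This lattice has no even overlattice, so it is saturated. A translation therefore removes the $\delta$-components, and what is left is a base of a parabolic subsystem. Thus \emph{every statement about two nodes passes from $I$ to $\hat I$ by conjugation}. In particular, the relations of (Q1) hold for $\hat I$.

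\section{Proof that the affine KLR algebra acts}

From now on $\lambda=2N\varrho$ with $N$ large, and all weights lie in the affine root lattice.

\begin{thm}\label{thm:action}
The dots extend to an action of the KLR algebra of $\hat\g$ on the $E_i$, $i\in\hat I$.
\end{thm}

Taking mates gives an action on the $F_i$. By \cite{CLa} we obtain a 2-representation of $\mathcal U_Q(\hat\g)$.

Morphisms of odd degree commute only up to a Koszul sign, which we remove as follows. Orient the diagram. For $\mu=\sum m_j\alpha_j$, put
\[
p(E_i\one_\mu)=\sum_{j\to i}m_j,\qquad p(\one_\mu F_i)=p(E_i\one_\mu)+\mu_i+1\pmod 2,
\]
and extend $p$ additively to words. The morphisms $X\to X'$ that we use have degree $p(X)+p(X')$ modulo $2$. Replacing the whiskering $Xg$ by $(-1)^{p(X)\deg g}Xg$ restores the interchange law for them. Let $\mathcal K$ be the resulting graded 2-category of sums and summands of words.

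\subsection{Morphisms of low degree}

\begin{lemma}\label{lem:low}
Let $J$ be a set of nodes of finite type, and let $X,X'$ be words in the $E_j$, $j\in J$. Consider the reduced KLR diagrams from $X$ to $X'$, one for each label-preserving permutation. If their least degree is $d$, and it is attained $m$ times, then $\Hom^{<d}(X,X')=0$ and $\dim\Hom^d(X,X')\le m$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the set of weights with nonempty variety in the relevant coset of the $J$-root lattice. It is finite and saturated. The split Grothendieck ring of kernels therefore receives a map from the generalized Schur algebra. Over $\Q(q)$ this algebra is $\prod_\nu\End V_J(\nu)$, with $\nu$ running over the $J$-dominant elements of $\Pi$ \cite{Do}.

For $Z\colon\mu\to\mu$, put $f(Z)=\sum_dq^d\dim\Hom^d(\one_\mu,Z)$. The shifts in the two adjunctions say that $q^{\mu^2}f$ is a trace. Hence
\[
f(Z)=\sum_\nu c_\nu\,q^{\nu^2-\mu^2}\operatorname{tr}_{V_J(\nu)}Z .
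\]
Since $f(\one_\mu)\in1+q\Z[[q]]$, descending induction on $\nu^2$ gives $c_\nu\in1+q\Z[[q]]$. If $Z$ is a word, the traces have nonnegative coefficients \cite[22.1.7]{Lu}. So the lowest term of $f(Z)$ does not depend on the $c_\nu$.

The same argument applies to the quotient of $\mathcal U_Q(\g_J)$ by the weights outside $\Pi$. Its objects in $\Pi$ are nonzero, since it acts on cyclotomic quotients. By adjunction, $\Hom^\bullet(X,X')$ has the same lowest term in the two settings. In the quotient, the bound is the spanning theorem of \cite{KL}.
\end{proof}

\subsection{Quadratic KLR and dot slides}

It suffices to treat nodes of the finite graph, and the arguments apply to any graph. We write $x_1,x_2,\dots$ and $\tau_1,\tau_2,\dots$ for dots and crossings numbered from the left.

Let $i\ne j$. Every morphism $E_iE_j\to E_jE_i$ commutes with $[\theta,-]$ for all $\theta$, hence with both dots. For $i\perp j$, let $\tau_{ij}$ and $\tau_{ji}$ be inverse isomorphisms.

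For $i\sim j$, let $\tau_{ij}$ be the map in (Q2), and choose $\theta(\alpha_i)=t_{ij}=-\theta(\alpha_j)$. On the cone $E_{ij}$, the map $[\theta,-]$ is represented by a triangular matrix whose diagonal entries are $t_{ij}(x_i-x_j)$. By (Q2) it is null-homotopic. The opposite corner of a null-homotopy is a closed map $\tau_{ji}$, and the diagonal entries give
\begin{equation}\label{eq:quad}
\tau_{ji}\tau_{ij}=t_{ij}(x_i-x_j),\qquad\tau_{ij}\tau_{ji}=t_{ij}(x_i-x_j).
\end{equation}

Now consider $E_i^2$. Its endomorphisms are $2\times2$ matrices over $\End^\bullet(E_i^{(2)})$, and $e=x_1+x_2$ is central because it has the form $[\theta,E_i^2]$. By (Q2) we can choose the decomposition so that
\[
x_1=\begin{pmatrix}0&*\\1&s\end{pmatrix}.\qquad\text{Put}\quad\tau=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
Then $\tau^2=0$ and $\tau x_1-x_2\tau=x_1\tau-\tau x_2=1+(s-e)\tau$. We must show that $s=e$.

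The lower left entry of $x_1x_2$ is $e-s$. Attach a new node $j$ to $i$. By \eqref{eq:quad}, the composite $E_i^2E_j\to E_jE_i^2\to E_i^2E_j$ is $(x_1-x_3)(x_2-x_3)$, so its lower left entry is $(e-s)E_j$. On the other hand, Lemma~\ref{lem:low} shows that there are no maps of degree below $2$ between $E_i^{(2)}E_j$ and $E_jE_i^{(2)}$. Both factors of the composite are therefore upper triangular. Hence $(e-s)E_j=0$, and so $e=s$.

\begin{lemma}\label{lem:z}
Let $j\sim k$. Let $X$ be the identity, or $F_i$ with $i\perp j$. Suppose that $XE_jE_k\one_\mu$ and $XE_kE_j\one_\mu$ are nonzero. Then one of $XE_kE_jE_j\one_{\mu-\alpha_j}$ and $XE_jE_jE_k\one_\mu$ is nonzero. Consequently, $x_j-x_k$ is nonzero on one of the first two words.
\end{lemma}

\begin{proof}
By adjunction, $E_j\one_\mu$ is a shifted summand of $E_jF_jE_j\one_\mu$. If $\mu_j\ge0$, the latter is a summand of $E_jE_jF_j\one_\mu$. If $\mu_j<0$, then $(\mu+\alpha_j+\alpha_k)_j\le0$, and $E_j\one_{\mu+\alpha_k}$ is likewise a shifted summand of $F_jE_jE_j$. Since $X$ commutes with $E_j$ and $F_j$, this gives the first claim.

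Suppose $x_j=x_k$ on both words. Then on the nonzero longer word one of the $j$-dots commutes with $\tau_{jj}$. As $\tau x\tau=\pm\tau$ and $\tau^2=0$, we get $\tau=0$. The dot slide relation then forces the identity to vanish, a contradiction.
\end{proof}

It follows that for $i\ne j$ both mates of $\tau_{ij}$ are isomorphisms. Indeed, each is a degree zero map between isomorphic kernels, and Lemma~\ref{lem:low} shows that the space of such maps has dimension at most one. If this space is nonzero, then so are $E_iE_j$ and $E_jE_i$, and $\tau_{ij}\neq0$ by \eqref{eq:quad} and Lemma~\ref{lem:z}.

\subsection{Cubic KLR with distinct labels}

Let $\Sigma$ be the cubical complex formed by the unit cubes of the affine root lattice all of whose vertices have nonempty variety. We use two facts about it.

\begin{lemma}\label{lem:sigma}
The complex $\Sigma$ is contractible.
\end{lemma}

\begin{proof}
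Filter $\Sigma$ by $\sum|m_i|$, where $\mu=\sum m_i\alpha_i$. It is enough to show that the descending link of each vertex $\mu\ne0$ is a cone. If $\mu\in\Z\delta$, the link is a full simplex, since $N$ is large. Otherwise we may assume, by symmetry, that $\mu^+=\sum\max(m_i,0)\alpha_i$ is not in $\Z\delta$. Then $(\mu^+)^2>0$, so some $i$ has $m_i>0$ and $\mu_i^+>0$.

Let $\nu$ be a vertex of a descending cube at $\mu$ that does not use the direction $i$. Then $\nu\le\mu^+$, with the same $i$-coordinate, so $\nu_i>0$. Hence $\nu-\alpha_i$ is a vertex of $\Sigma$. The link is thus a cone with apex $i$.
\end{proof}

\begin{lemma}\label{lem:cube}
Consider a cube of $\Sigma$ of dimension at most four, with set of directions $S$. Write $S=S_+\sqcup S_-$ with no edges inside $S_\pm$. The word that crosses the cube using $F_i$ for $i\in S_+$ and $E_i$ for $i\in S_-$ is nonzero.
\end{lemma}

\begin{proof}
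The letters commute, so we may factor the word through a vertex $\nu$ of maximal norm. Suppose that the steps from $\nu$ to either end can be ordered so that the norm never increases. For such a step, the identity is a shifted summand of the step followed by its adjoint. So $\one_\nu$ is a shifted summand of a word containing ours, and ours is nonzero.

To order the steps, note that two of them have inner product $1$ if their labels are adjacent, and $0$ otherwise. Take a label $l$ with at most one neighbour among the steps to be ordered. If its step lowers $\nu^2$, it lowers it by at least $2$, and we put it last. Otherwise it preserves $\nu^2$, and we put it first. In both cases the remaining steps can be ordered by induction.
\end{proof}

Let $i,j,k$ be distinct. Use the invertible mates of $\tau_{ij}$ and $\tau_{ik}$ to turn the maps $\tau_1\tau_2\tau_1$ and $\tau_2\tau_1\tau_2$ on $E_iE_jE_k$ into two maps
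\[
f,f'\colon F_iE_jE_k\to F_iE_kE_j .
\]
One is $F_i\tau_{jk}$, and the other is conjugate to $\tau_{jk}F_i$. If the cube is not in $\Sigma$, one of these two words factors through a missing vertex, so the cubic relation is trivial.

Suppose that the cube is in $\Sigma$. In an ordering in which $S_+$ precedes $S_-$, both composites are nonzero, because up to invertible crossings their mates are isomorphisms of the word in Lemma~\ref{lem:cube}. For any ordering in which both are nonzero, Lemma~\ref{lem:low} defines a scalar $c(i,j,k)$ by $\tau_1\tau_2\tau_1=c(i,j,k)\,\tau_2\tau_1\tau_2$.

We claim that $c(i,k,j)$ is then defined, and equals $c(i,j,k)^{-1}$. Let $g,g'$ be the analogues of $f,f'$ in the other direction. If $j\perp k$, they are the inverses of $f,f'$. If $j\sim k$, then
\[
gf=g'f'=t_{jk}(x_j-x_k),\qquad fg=f'g'=t_{jk}(x_j-x_k).
\]
There are no triangles, so $i$ is orthogonal to $j$ or to $k$. By Lemma~\ref{lem:z}, one of these two composites is nonzero. The claim follows from Lemma~\ref{lem:low}. The same argument with the other adjunction exchanges $i$ and $j$.

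So $c$ is an alternating $\C^\times$-valued 3-cochain on $\Sigma$. It is a cocycle. Indeed, order the labels of a 4-cube with $S_+$ first. The composite of six crossings that reverses them is nonzero, again by Lemma~\ref{lem:cube}. The cycle of eight braid moves among reduced words for the longest element of $S_4$ passes once over each face, with its boundary orientation. Hence the product of the eight scalars is $1$.

Rescaling $(\tau_{ij},\tau_{ji})$ by $(b,b^{-1})$ preserves \eqref{eq:quad}, and changes $c$ by the coboundary of $b$. By Lemma~\ref{lem:sigma} we can arrange that $c=1$.

\subsection{Cubic KLR with repeated labels}

For the labels $iii$, $iij$ and $jii$, both sides of the relation lie in a space of dimension at most one, by Lemma~\ref{lem:low}. For $iii$, the map $\phi\mapsto\phi x_1-x_3\phi$ sends both sides to $\tau_1\tau_2$. For $iij$, it sends both sides to the double crossing $E_iE_iE_j\to E_jE_iE_i$. If this common value is nonzero, the two sides are equal. If it is zero, both sides vanish, because it is a factor of each. The case $jii$ is symmetric. The case $iji$ with $i\perp j$ follows by inverting crossings.

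Finally let $i\sim j$. On $E_iE_jE_i$, put $e=t_{ij}\tau_1\tau_2\tau_1$ and $e'=-t_{ij}\tau_2\tau_1\tau_2$. By \eqref{eq:quad} and the dot slides, these are idempotents. Their images are shifts of $E_jE_i^{(2)}$ and $E_i^{(2)}E_j$. By the cases $iij$ and $jii$, and since $\tau_{ii}^2=0$, they are orthogonal. The Serre relation and a count of indecomposable summands give $e+e'=1$. This is the last relation, and Theorem~\ref{thm:action} is proved.\qed

\section{The action of root modules}

Let $u$ be the structure sheaf of the point $\M_\lambda$. Put $u_r=\Theta_{x_r}^{-1}u$. Since $(\lambda,\beta_r)>0$, the object $u_{r-1}$ is killed by $E_{k_r}$, and $u_r=F_{k_r}^{((\lambda,\beta_r))}u_{r-1}$. The Euler form is
\[
\la X,X'\ra=\sum_{k,d}(-1)^kq^d\dim\Hom(X,X'\la d\ra[k]).
\]

\subsection{Purity}

\begin{prop}\label{prop:pure}\
\begin{enumerate}
\item For words $X,X'$ in the $E_i,F_i$, we have $\Hom(Xu,X'u\la d\ra[k])=0$ if $k\ne0$.
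\item For fixed $x,x'\in U^-$ and fixed $r$, the order of $\la xu_r,x'u_r\ra$ at $q=0$ is bounded below independently of $N$.
\item If $\mathbf i$ has weight in $\Z\delta$, then $F_{\mathbf i}u$ is a sum of objects $u\la d\ra$, with $|d|$ bounded independently of $N$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V(\lambda)$ be the level zero extremal weight module, with generator $v$. Write $t_{\omega_i}s_i=y\pi$ with $y\in\hat W$ and $\pi\in\Omega$. Put $P_{i,m}=\mathsf T_{y^{-1}}^{-1}(F_{\pi(i)}^{(m)})F_i^{(m)}$. We use the following results of \cite{Kas,BCP,Na3,BN}.
\begin{itemize}
\item Let $\mathsf R$ be the ring of Laurent polynomials in variables $z_{i,1},\dots,z_{i,w_i}$ that are symmetric for each $i$. It acts on $V(\lambda)$, commuting with all $E_j,F_j$, and its integral elements preserve the crystal lattice. The weights $\lambda+\Z\delta$ form the free module $\mathsf Rv$, whose global basis is given by products of Schur functions.
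\item The vector $P_{i,m}v$ is a multiple of $e_{i,m}v$, where $e_{i,m}$ is the $m$th elementary symmetric function of the $z_{i,\bullet}^{-1}$.
\item The global basis is orthonormal modulo $q$ for the bilinear form in which $F_j1_\mu$ is adjoint to $q^{\mu_j-1}E_j$. A canonical basis element of $U^-$ sends each Weyl group translate of $v$ to a global basis element or to zero.
\end{itemize}

Take the \emph{split} Grothendieck group of complexes with proper support on the $\M_\mu$. It is free over $\Z[q^{\pm1},t^{\pm1}]$, where $t=[1]$, and it is an integrable module in which $[u]$ is extremal. So $v\mapsto[u]$ defines a module map. It restricts on $\mathsf Rv$ to a ring homomorphism $\chi\colon\mathsf R\to\Q(q)[t^{\pm1}]$. We claim that
\begin{equation}\label{eq:chi}
\chi(s)\in\Z\quad\text{for every product $s$ of Schur functions.}
\end{equation}

Each positive root made negative by $y^{-1}$ has the form $k\delta-\gamma$, with $\gamma>0$ and $\gamma\ne\alpha_i$. For such $\gamma$, the weight $\lambda-m\alpha_i+\gamma$ does not occur. Therefore, starting from the weights $\lambda-m\alpha_i$, every factor of $T_y^{-1}$ acts by a single unshifted divided power. The same holds for Lusztig's operators. Hence $P_{i,m}v$ is a monomial in divided powers applied to $v$, and its image is the class of
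\[
X=T_i^{-1}F_i^{(m)}T_i(\det V_i\otimes Z),\qquad Z=F_i^{(m)}u .
\]
Let $n=w_i$. Then $Z$ is a line bundle on the zero section of $T^*\mathrm{Gr}(m,n)$. By adjunction,
\[
\RHom(X,u)=\RHom\big(\det V_i\otimes Z,\ \Theta_iF_i^{(n-m)}u\big)\la m(n-m)\ra .
\]

The object $\Theta_iF_i^{(n-m)}u$ is an iterated cone of shifts of $Z$. Like $Z$, it has no negative self-extensions and only scalar endomorphisms, even non-equivariantly. It is therefore a single shift of $Z$: otherwise, map its top cohomology onto a twist of $Z$, and embed that in its bottom cohomology. The $b$th term of the Rickard complex contributes $Z[b]$ with multiplicity
\[
q^b\begin{bmatrix}n-m+b\\ m\end{bmatrix}\begin{bmatrix}m\\ b\end{bmatrix},\qquad b\le m .
\]
The power $q^{m(n-m+1)}$ occurs just once, at $b=m$, so it cannot cancel. Thus $\Theta_iF_i^{(n-m)}u=Z[m]\la-m(n-m+1)\ra$.

By Bott's theorem, $H^a(\mathrm{Gr}(m,n),\Omega^b\otimes(\det V_i)^{-1})=0$ unless $a=b=0$. Hence
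\[
\RHom(\det V_i\otimes Z,Z)=\Lambda^mW_i^*\{-m\}=\Lambda^mW_i^*\la m\ra[-m].
\]
All the shifts cancel, and $X=u^{\oplus\binom nm}$. Now $P_{i,m}v=c\,e_{i,m}v$ with $c$ a bar-invariant element of $\Z[q^{\pm1}]$. Also $\chi(e_{i,m})\in\Z[q^{\pm1},t^{\pm1}]$. Their product is $\binom nm$, so both are integers. The $e_{i,m}$ and the $e_{i,w_i}^{-1}$ generate $\mathsf R$ over $\Z$. As $\chi(e_{i,w_i})$ is a unit, it is $\pm1$. This proves \eqref{eq:chi}.

By \eqref{eq:chi}, the image of $\chi$ does not involve $t$. With adjunction, this gives (1). For (3), expand $F_{\mathbf i}$ in the canonical basis and apply \eqref{eq:chi}.

For (2) we may take $x,x'$ in the canonical basis. The adjunction in the bilinear form agrees with that in (Q1). So the Euler form is $\chi(h)$, where $hv$ is obtained from $v$ by applying $x'$ and then the adjoint of $x$ to the relevant translate of $v$, and translating back. By almost orthonormality, $hv$ has regular pairing with each $sv$. Hence the coefficients of $h$ in the Schur basis are regular at $q=0$. Now use \eqref{eq:chi}.
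\end{proof}

Let $\cP$ be the graded additive category generated by the summands of the objects $Xu$. By (1), $\Com(\cP)$, the bounded homotopy category, is equivalent to the thick subcategory generated by $\cP$. The KLR action gives an exact functor
\[
\Xi_N\colon D^b(R\text{-gmod})\to\Com(\cP),\qquad Re(\mathbf i)\mapsto F_{\mathbf i}u .
\]
Exact dg functors on $\Com(\cP)$ are determined by their restrictions to $\cP$, and those that preserve $\cP$ have no negative extensions between them. A complex of such functors therefore has a unique convolution. In particular, the kernel $\Theta_i$ acts on $\Com(\cP)$ as the Rickard complex.

\subsection{Drinfeld generators}

Put $F_{i,n}=Y^{-n\omega_i}(F_i)=F_i\otimes\mathcal L^n$. Let $\bar F_{i,n}$ be the cone of its dot $F_{i,n}\la-2\ra\to F_{i,n}$.

\begin{prop}\label{prop:root}
There are natural isomorphisms
\[
\Xi_N(\Delta_{i,n}\circ M)\cong F_{i,n}\Xi_N(M),\qquad\Xi_N(\bar\Delta_{i,n}\circ M)\cong\bar F_{i,n}\Xi_N(M).
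\]
\end{prop}

\begin{proof}
Work in $\Com(\mathcal K)$, with KLR modules replaced by their projective resolutions. There the Rickard complexes are invertible and satisfy the braid and rank two relations of (Q3), by \cite[\S6]{CK} and \cite[\S5]{Ca1}. In our normalization, $\Theta_k(F_j)=\Cone(F_kF_j\la-1\ra\to F_jF_k)$ for $k\sim j$. We show by induction on the length of $x$ that, in every weight,
\begin{equation}\label{eq:ST}
\cS_xP_j\cong\Theta_x(F_j)\qquad\text{if }x\alpha_j>0 .
\end{equation}

Choose $k$ with $x\alpha_k<0$. Write $x=x'x''$, where $x'$ is minimal in its coset modulo $\la s_j,s_k\ra$. If $x''\alpha_j$ is simple, both sides reduce to the case of $x'$. Otherwise $x''=s_k$ and $k\sim j$. Put $A=\cS_{x'}P_k$ and $A'=\cS_{x'}P_j$. By induction, both sides of \eqref{eq:ST} are cones of maps $AA'\la-1\ra\to A'A$. By conjugation and Lemma~\ref{lem:low}, the space of such maps has dimension at most one.

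It remains to see that both maps are nonzero when $AA'$ and $A'A$ are. Each map belongs to an action of the rank two KLR algebra on $A,A'$. One action is obtained from $\cS_{x'}$, and the other by conjugation. The first assertion of Lemma~\ref{lem:z} passes to $A,A'$ by adjunction and conjugation. Its second assertion then holds for either action. So both crossings are nonzero by \eqref{eq:quad}, and \eqref{eq:ST} follows.

Now let $\beta_r=\alpha_i+n\delta$. Choose a dominant $\xi$ with $\xi_i=n$ and all other $\xi_j$ large. Then $t_\xi$ makes $\beta_1,\dots,\beta_{r-1}$ negative. So $t_{-\xi}=x_{r-1}x''$ with lengths adding, and $x''\alpha_i=\alpha_{k_r}$. By Proposition~\ref{prop:E0},
\[
F_{i,n}=Y^{-\xi}(F_i)=\Theta_{x_{r-1}}\Theta_{x''}(F_i)\cong\Theta_{x_{r-1}}(F_{k_r}).
\]
With \eqref{eq:ST}, this gives the first isomorphism.

On KLR modules, $[\theta,-]$ is given up to sign by the central element $\sum_k\theta(\alpha_{i_k})x_k$. By (R2), this acts on $\Delta_{i,n}$ as $\theta(\alpha_i)z$. Taking cones gives the second isomorphism.
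\end{proof}

\subsection{Euler forms}

Let $\la x,y\ra$ be the Euler form of KLR modules on $U^-$.

\begin{prop}\label{prop:euler}
For $x\in U^-$ and $y\in U_q(\mathfrak n[t])$ of the same weight, $\la xu,yu\ra$ converges $q$-adically to $\la x,y\ra$ as $N\to\infty$.
\end{prop}

\begin{proof}
Fix a large $l$. Put $U_l=\Q(q)$ and $U_{r-1}=\bigoplus_mF_{k_r}^m\mathsf T_{k_r}U_r$, so that $y\in U_0$. We prove that $\la xu_r,yu_r\ra\to\la x,y\ra$ for all $y\in U_r$ and all $x\in U^-$ of the same weight. We use descending induction on $r$, and then induction on the height. The case $r=l$ is trivial.

Let $k=k_r$ and $y\in U_{r-1}$. Let $\partial$ be right adjoint to left multiplication by $F_k$ for the KLR form. It is Lusztig's twisted derivation. By \cite[\S38]{Lu}, it kills $\mathsf T_kU_r$ and preserves $U_{r-1}$. Moreover $U^-=F_kU^-\oplus\ker\partial$ and $\mathsf T_k^{-1}\ker\partial\subset U^-$.

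Since $E_ku_{r-1}=0$, the right adjoint of the functor $F_k$ sends $yu_{r-1}$ to
\[
\big(\partial y+q^{2(\lambda,\beta_r)}\partial'y\big)u_{r-1},
\]
where $\partial'$ is an operator on $U^-$ that does not depend on $N$. By Proposition~\ref{prop:pure}(2), the second term contributes nothing in the limit. This settles the case $x\in F_kU^-$, by induction on the height. The left adjoint is given by the bar-conjugate formula, and it settles the case $y\in F_kU_{r-1}$ in the same way.

In the remaining case, $x=\mathsf T_kx'$ and $y=\mathsf T_ky'$ with $x'\in U^-$ and $y'\in U_r$. Then $\la xu_{r-1},yu_{r-1}\ra=\la x'u_r,y'u_r\ra$, because $\Theta_k$ is an equivalence. Also $\la x,y\ra=\la x',y'\ra$, by (R1) and (R4).
\end{proof}

\section{Proof of the main theorem}

\subsection{The action of the Hall category}

Let $\iota\colon\mathfrak Z\to\M_{\lambda-\beta}$ be the derived zero locus of $a\colon W\to V$. It is also the stable locus in the total space of $\Hom(V,W)$ over $\cM_\beta$. Let $\mathsf r\colon\mathfrak Z\to\cM_\beta$ be the projection. For $M\in\cH_\beta$, put
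\[
\Phi_N(M)=\iota_*\mathsf r^*M\otimes\bigotimes_i(\det V_i)^{w_i-1}\Big\{\tbinom{\dim V_i}{2}\Big\}.
\]

\begin{prop}\label{prop:hall}\
\begin{enumerate}
\item There are natural isomorphisms
\[
\Phi_N(\cO_{i,n}*M)\cong F_{i,n}\Phi_N(M),\qquad\Phi_N(\bar\cO_{i,n}*M)\cong\bar F_{i,n}\Phi_N(M).
\]
\item Let $M\in\cH^+_{\beta,n}$ and $M'\in\cH^+_{\beta,n'}$, and let $N$ be large in terms of $M,M'$. If $n=n'$, then $\Phi_N$ is bijective on $\Hom(M,M')$. If $n<n'$, then $\Hom(\Phi_NM,\Phi_NM')=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Consider stable triples such that $B$ and $a$ take values in a hyperplane $V'\subset V$. The Hecke correspondence $\B$ is cut out transversally by the moment map, regarded as a section of $\Hom(V,V')$ \cite[\S5]{Na1}. The same equation defines the correspondence for $\cO_{i,0}*-$. Imposing $a=0$ in $\Hom(W,V')$ therefore gives both $\B\times_{\M_{\lambda-\gamma}}\mathfrak Z$ and the pullback of the Hall correspondence along $\mathsf r$. The first isomorphism follows by base change, and the line bundles agree by \eqref{eq:F}.

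For $\bar\cO_{i,n}$, the moment map takes values in the whole parabolic subalgebra. Deform the equation in the direction of the node $i$. The extra equation then says that the deformation parameter vanishes. So $\cO_\B$ is replaced by $j^*j_*\cO_\B$, where $j$ is the inclusion of the product of quiver varieties in its one-parameter deformation. After the shift $\la-2\ra[1]$, this is the cone of the obstruction class \cite[\S2]{CK}, that is, of the dot.

(2) The complex $\iota^*\iota_*\mathsf r^*M$ is filtered by the objects $\mathsf r^*M\otimes\Lambda^c\Hom(W,V)^*[c]$. At an unstable point, some $V_i\to W_i$ is not injective. So the unstable locus has fibrewise codimension at least $2N-\max_i\dim V_i$. Since $R\mathcal Hom(M,M')$ is bounded below, removing this locus has no effect on a given cohomological degree once $N$ is large. In that range, $\RHom(\Phi_NM,\Phi_NM')$ is filtered by
\[
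\RHom\big(M,\ M'\otimes\mathrm{Sym}^{c'}\Hom(W,V)\otimes\Lambda^c\Hom(W,V)\big)[-c],
\]
up to equivariant shifts. The scalars in $G$ act on $\Hom(W,V)$ with weight one, so this term vanishes unless $n=n'+c+c'$. The term with $c=c'=0$ is the one induced by $\Phi_N$.
\end{proof}

\subsection{Passing to the limit}

Fix a non-principal ultrafilter on the set of $N$, and let $\Bbbk$ be the corresponding ultrapower of $\C$. It is algebraically closed, of characteristic zero, and has the cardinality of the continuum, so $\Bbbk\cong\C$. The categories, products and generators in Theorem~\ref{thm:main} are defined over $\Q$. It therefore suffices to prove the theorem after extending scalars to $\Bbbk$, and we now do so.

Let $\mathcal D$ be the ultraproduct of the dg categories of equivariant coherent complexes on the quiver varieties. Its objects are sequences, and its Hom complexes are degreewise ultraproducts. The functors $\Xi_N$ and $\Phi_N$ induce $\Bbbk$-linear exact functors
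\[
D^b(R\text{-gmod})\xrightarrow{\ \Xi\ }\mathcal D\xleftarrow{\ \Phi\ }\cH^+_{\beta,n}.
\]
The ultrapower of a finite-dimensional space is its extension of scalars. So $\Phi$ is fully faithful, by Proposition~\ref{prop:hall}(2). By Propositions~\ref{prop:root} and~\ref{prop:hall}(1),
\begin{equation}\label{eq:match}
\Xi\Delta_{\mathbf a}\cong\Phi\cO_{\mathbf a},\qquad\Xi\bar\Delta_{\mathbf a}\cong\Phi\bar\cO_{\mathbf a}.
\end{equation}
In particular $\Xi(\cA_{\beta,n})\subset\Phi(\cH^+_{\beta,n})$, by Lemma~\ref{lem:klr}.

\begin{lemma}\label{lem:bad}
If $\mathbf i$ is a bad word of weight $\beta+n\delta$, then $\Hom_{\mathcal D}(F_{\mathbf i}u,\Phi M)=0$ for all $M\in\cH^+_{\beta,n}$.
\end{lemma}

\begin{proof}
Let $\mathcal D_n$ be the left orthogonal of the categories $\Phi(\cH^+_{\beta,n'})$ with $n'>n$. It is thick. It is also stable under $(X_N)\mapsto(X_N^{\oplus m_N})$ for arbitrary multiplicities $m_N$. We show by induction on $n$ that $F_{\mathbf i}u\in\mathcal D_n$ for every word of weight $\beta+n\delta$, and that $F_{\mathbf i}u\in\mathcal D_{n-1}$ for every bad one.

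Let $\mathbf i=\mathbf i'\mathbf i''$, where the final segment $\mathbf i''$ makes $\mathbf i$ bad. If the weight of $\mathbf i''$ modulo $\delta$ is not in $Q_+$, then $F_{\mathbf i''}u=0$. Otherwise this weight is $m\delta$ with $m\ge1$. By Proposition~\ref{prop:pure}(3), $F_{\mathbf i}u$ is then a sum of finitely many shifts of $F_{\mathbf i'}u$, with multiplicities. So it lies in $\mathcal D_{n-1}$.

Let $e$ be the sum of the bad idempotents. By (R1), $\RHom_R(ReR,L)=0$ for every simple $R^+$-module $L$. So $ReR$ has a finite resolution by sums of shifted summands of $Re$, and $\Xi(ReR)\in\mathcal D_{n-1}$. Also $\Xi(R^+)\in\Phi(\cH^+_{\beta,n})\subset\mathcal D_n$, by Proposition~\ref{prop:hall}(2). Hence $\Xi(R)\in\mathcal D_n$.
\end{proof}

\begin{prop}\label{prop:ff}
The functor $\Xi$ is fully faithful on $\cA_{\beta,n}$.
\end{prop}

\begin{proof}
Let $R=R(\beta+n\delta)$ and $\mathsf B=\End^\bullet_{\mathcal D}(\Xi R)$. Put $\Gamma M=\mathsf B\otimes_R^LM$. By Proposition~\ref{prop:pure}(1),
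\begin{equation}\label{eq:adj}
\Hom_{\mathcal D}(\Xi M',\Xi M)=\Hom_{D(R)}(M',\Gamma M).
\end{equation}
So we must show that the unit $\eta\colon M\to\Gamma M$ is an isomorphism for $M\in\cA_{\beta,n}$. The functor $\Gamma$ is right $t$-exact and has finite amplitude. By Proposition~\ref{prop:pure}(2), the grading on the cohomology of $\Gamma M$ is bounded below. By Lemma~\ref{lem:bad}, this cohomology consists of $R^+$-modules.

We first show that $\Gamma$ takes finite-dimensional $R^+$-modules to modules. If not, let $k>0$ be maximal such that $H^{-k}\Gamma$ is nonzero on some such module. Then $H^{-k}\Gamma$ is left exact on these modules, and is nonzero on a simple one. By Lemma~\ref{lem:klr} it is nonzero on some $\bar\Delta_{\mathbf a}$. By the same lemma, $H^{-k}\Gamma\bar\Delta_{\mathbf a}$ receives a nonzero map from a shift of some $\Delta_{\mathbf b}$. It is the lowest cohomology of $\Gamma\bar\Delta_{\mathbf a}$. So \eqref{eq:adj}, \eqref{eq:match} and the full faithfulness of $\Phi$ give
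\[
\Hom(\cO_{\mathbf b},\bar\cO_{\mathbf a}\la d\ra[-k])\ne0
\]
for some $d$. This contradicts Lemma~\ref{lem:neg}.

Let $L$ be a simple $R^+$-module. Apply Proposition~\ref{prop:euler} with $y=[L]$ and $x=F_{\mathbf i}$, for every word $\mathbf i$. It shows that the module $\Gamma L$ has the same graded character as $L$. In particular $\Xi L\ne0$. The map $\eta_L$ corresponds to the identity of $\Xi L$, so it is nonzero, and hence an isomorphism. Therefore $\eta$ is an isomorphism on all finite-dimensional $R^+$-modules.

Finally, $\bar\Delta_{\mathbf a}$ is the Koszul complex of $\Delta_{\mathbf a}$ with respect to the variables $z$. So the Koszul complex of $\Cone(\eta_{\Delta_{\mathbf a}})$ is acyclic. These variables have positive degree and the grading is bounded below, so the cone is zero. The $\Delta_{\mathbf a}$ generate $\cA_{\beta,n}$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
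The functors $\Xi|_{\cA_{\beta,n}}$ and $\Phi|_{\cH^+_{\beta,n}}$ are fully faithful, and their sources are idempotent complete. By Lemma~\ref{lem:klr} and \eqref{eq:match}, their images are the same thick subcategory of $\mathcal D$. Put $\Psi=\Phi^{-1}\Xi$. It commutes with $\la1\ra$ and preserves the unit. By Propositions~\ref{prop:root} and~\ref{prop:hall}(1), it intertwines $\Delta_{i,m}\circ-$ with $\cO_{i,m}*-$. The last assertion was deduced from Lemma~\ref{lem:gen}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take the tilting object $\Psi(R^+)$, and transport the standard $t$-structure. The heart is affine highest weight by (R1), and it contains $\cO_{\mathbf a}=\Psi\Delta_{\mathbf a}$. The classes of the $\Delta_{\mathbf a}$ span $U_q(\mathfrak n[t])$ by (R3), so $\Psi$ is multiplicative on Grothendieck groups. Self-dual simple KLR modules give the dual canonical basis by \cite{VV1}.
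\end{proof}

\end{document}
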